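\documentclass[12pt]{article}
\parskip=\medskipamount
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\ve{\varepsilon}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\G{\mathbb G}

\begin{document}
\title{Square-free Schr\"odinger}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf (1).} Bourgain \cite{B} studied the operator
$$
H=\Delta+\lambda\mu\qquad(\lambda\neq0)\eqno{(1.0)}
$$
on $\Z_+=\{1,2,\dots\}$, where $(\Delta\psi)_n=\psi_{n+1}+\psi_{n-1}$, $\psi_0=0$, and $\mu$ is the Moebius function. He showed that for almost every energy the Dirichlet solution grows exponentially along a subsequence. He asked about Anderson localization, that is, the existence of an orthonormal basis of exponentially decaying eigenfunctions.

One expects localization because the signs of $\mu$ are conjectured to be random. We show that the sieve which produces the \emph{zeros} of $\mu$ is enough to localize, at every coupling and every energy.

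Write $\mu=\mathcal L\mu^2$, with $\mathcal L$ the Liouville function. Give $\G=\prod_p\Z/p^2\Z$ its Haar probability measure, and for $z\in\G$ put
$$
\eta_z(n)=\begin{cases}1&\text{if } n+z_p\not\equiv0\pmod{p^2}\text{ for all primes }p,\\ 0&\text{otherwise.}\end{cases}\eqno{(1.1)}
$$
Thus $\eta_0=\mu^2$ on $\Z_+$, and the law of $\eta_z$ is the limiting distribution of the translates of $\mu^2$. This is the square-free flow of \cite{Sa}, with $z$ in the role of the phase. Let $\gamma(E)$ be the Lyapunov exponent of $\Delta+\lambda\eta_z$.

\begin{theorem}
For every $\lambda\neq0$ there is $c>0$ such that $\gamma(E)\geq c$ for all $E\in\R$, and such that for almost every $z$ the operator $\Delta+\lambda\eta_z$, both on $\Z$ and on $\Z_+$, has an orthonormal basis of eigenfunctions satisfying $|\psi_n|\leq C_\psi e^{-c|n|}$.
\end{theorem}

No choice of signs destroys the point spectrum.

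\begin{theorem}
Let $\lambda\neq0$ and let $\ve\in\{1,-1\}^\Z$ be arbitrary. For almost every $z$, the operator $H_z=\Delta+\lambda\ve\eta_z$, both on $\Z$ and on $\Z_+$, has pure point spectrum, and each eigenfunction satisfies
$$
|\psi_n|\leq\exp\big(-|n|/(\log\log|n|)^{400}\big)\quad\text{for $|n|$ large.}\eqno{(1.2)}
$$
Moreover, with $c,C>0$ depending only on $\lambda$,
$$
\E\sup_{t\in\R}|\langle\delta_y,e^{-itH_z}\delta_x\rangle|\leq Ce^{-|x-y|^c}\eqno{(1.3)}
$$
for all $x,y$ on $\Z$, and for $x=1$ and all $y$ on $\Z_+$.
\end{theorem}

For $\ve=\mathcal L$, the operator (1.0) is the member $z=0$ of this family. Theorem 2 thus gives localization, with the slightly weaker rate (1.2), for almost every phase. We do not settle the question for the single phase $z=0$.

The argument of \cite{B} goes through the operators $\Delta+\lambda\omega$, where $\omega$ is distributed as a random translate of $\mu$. For these we reduce Anderson localization to a small part of Chowla's conjecture. Let $S$ be the shift, and extend $\mu$ and $\mathcal L$ to $\Z$ by the value 1. Suppose that along a sequence $N_k\to\infty$
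$$
\frac1{N_k}\sum_{j<N_k}\delta_{S^j\mu}\to\nu,\qquad\frac1{N_k}\sum_{j<N_k}\delta_{S^j\mathcal L}\to\kappa .
$$

\begin{theorem}
Assume that the primes $p$ for which $e^{2\pi i/p}$ is not an eigenvalue of $S$ on $L^2(\kappa)$ have positive lower density among the primes. Let $\lambda\neq0$. Then $\Delta+\lambda\omega$, on $\Z$ and on $\Z_+$, satisfies Anderson localization for $\nu$-almost every $\omega$. For almost every ergodic component of $\nu$, the Lyapunov exponent has a positive lower bound on $\R$.
\end{theorem}

Chowla's conjecture says that $\kappa$ is Bernoulli, and then no $e^{2\pi i/p}$ is an eigenvalue. Our hypothesis is much weaker, and allows $\kappa$ to have zero entropy. We cannot verify it; see \cite{FLR} for the problem of the rational spectrum of $\kappa$. The other theorems are unconditional. The next one concerns the square-free integers themselves, with no phase.

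\begin{theorem}
Let $\lambda\neq0$ and $H=\Delta+\lambda\mu^2$ on $\Z_+$.

{\rm(i)} For almost every $w\in\R$, the operator $H+w\langle\delta_1,\cdot\rangle\delta_1$ has a basis of eigenfunctions, each decaying exponentially at the rate $\gamma(E)\geq c$.

{\rm(ii)} For $H$ itself there are $c,C>0$ such that for all $t\in\R$ and $X\geq2$
$$
\Big(\sum_{n>X}|\langle\delta_n,e^{-itH}\delta_1\rangle|^2\Big)^{1/2}\leq C(1+|t|)^2\exp\big(-e^{(\log X)^c}\big).\eqno{(1.4)}
$$
\end{theorem}

By (1.4), the wave packet spreads no farther than $\exp((\log\log t)^C)$. In particular all transport exponents vanish, and by \cite{L} the spectral measure is carried by a set of Hausdorff dimension zero.

The sequence $\eta_z$ takes two values, has zero entropy, and has pure point dynamical and diffraction spectrum (\cite{CS}, \cite{BMP}). It has arbitrarily long runs of zeros, so the spectra above contain $[-2,2]$. Kotani's theorem \cite{Ko} gives $\gamma(E)>0$ only for almost every $E$. The localization theorems for Bernoulli potentials \cite{CKM}, including the non-stationary one \cite{GK}, require independent values. Over systems of zero entropy, localization is known for instance for analytic quasi-periodic potentials at large coupling \cite{BG} and for monotone ones at all couplings \cite{JK}; these take a continuum of values. We know of no earlier arithmetic potential with finitely many values for which localization is proved at all couplings and energies. The theorems also bear on the question, discussed in \cite{DS}, of how little disorder suffices to imitate a random potential.

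In a window of length $n$, the primes $p>\sqrt n$ supply about $\sqrt n/\log n$ independent choices. In (2) and (3) we show that these produce growth $\exp(n^{1/2-o(1)})$, and exclude resonances at precision $\exp(-n^{1/2+o(1)})$. The growth is too weak, compared with this precision, to start the usual multiscale analysis. The way out, in (4), is to measure the loss at a resonance by the actual norm of a short block rather than by its length. A pigeonhole argument over the scales then starts the induction.

\bigskip

\noindent
{\bf (2).} We write $|\cdot|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix, and $\|\cdot\|$ for the operator norm. Note that $|M^{-1}|=|M|$ on $SL_2(\R)$.

The use of a unitary representation in the next lemma follows \cite{SVW}. The second estimate was suggested by the energy method of \cite{GKM}. The constants do not depend on the matrices $A_i$, which is essential below.

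\begin{lemma}
Let $M=A_r\sigma_rA_{r-1}\cdots A_1\sigma_1A_0$, where the $A_i\in SL_2(\R)$ are fixed and the $\sigma_i$ are independent, $\sigma_i$ being uniformly distributed on
$$
\Big\{1,\ \begin{pmatrix}1&\alpha_i\\0&1\end{pmatrix},\ \begin{pmatrix}1&0\\ \beta_i&1\end{pmatrix}\Big\},\qquad|\alpha_i|,|\beta_i|\geq\lambda_0>0.
$$
There are $c,C>0$, depending only on $\lambda_0$, such that for $K\geq2$ and unit vectors $u,v$
$$
\P\big[|M|\leq K\big]\leq CKe^{-cr},\eqno{(2.1)}
$$
$$
\P\big[|M|\leq K,\ |\langle Mu,v\rangle|\leq\tfrac1{100}K^{-3}\big]\leq C(\log K)^{1/2}e^{-cr}.\eqno{(2.2)}
$$
\end{lemma}

\begin{proof}
Represent points of the projective line by unit vectors, and let $d(\xi,\xi')=|\xi\wedge\xi'|$. This is a metric, and
$$
d(M\xi,M\xi')=\frac{d(\xi,\xi')}{|M\xi|\,|M\xi'|}.\eqno{(2.3)}
$$
Hence the measure $d\xi\,d\xi'/d(\xi,\xi')^2$ on pairs, denoted mes, is invariant under $SL_2(\R)$. So $\pi(M)f=f\circ M^{-1}$ is a unitary representation on its $L^2$ space.

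Let $U,L$ be the upper and lower triangular values of $\sigma_i$. Take $\|f\|_2=1$, and put
$$
\tau=\max(\|\pi(U)f-f\|_2,\|\pi(L)f-f\|_2),\qquad k=\lceil2/\lambda_0\rceil.
$$
Let $Y_1$, resp.\ $Y_2$, be the set of pairs whose first entry $(x,y)$ has $|x|<|y|$, resp.\ $|x|>|y|$. The sets $Y_1,U^kY_1,U^{2k}Y_1$ are disjoint, so $f$ has norm at most $3^{-1/2}$ on one of them. It therefore has norm at most $3^{-1/2}+2k\tau$ on $Y_1$. The same holds on $Y_2$, using $L$. Since $Y_1\cup Y_2$ has full measure, $\tau\geq1/(20k)$. Thus
$$
\|\tfrac13(f+\pi(U)f+\pi(L)f)\|_2^2\leq1-\tau^2/9,
$$
and by independence $\|\E\pi(M)\|\leq e^{-cr}$. Now $\langle\pi(M)1_{F'},1_F\rangle$ is non-negative, and equals $\text{mes}\,F$ when $M^{-1}F\subset F'$. Therefore
$$
\P[M^{-1}F\subset F']\leq e^{-cr}(\text{mes}\,F'/\text{mes}\,F)^{1/2}.\eqno{(2.4)}
$$

For (2.1), take $F=\{d\geq\frac12\}$ and $F'=\{d\geq\frac12K^{-2}\}$, so that $\text{mes}\,F'\leq CK^2$.

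For (2.2), let $h=K^{-2}/100$, and let $B$ be the closed ball of radius $h$ about the direction $v^\perp$. Put
$$
F=\{(\xi,\xi')\in B\times B:\ d(\xi,\xi')\geq h\},
$$
$$
F'=\{(\xi,\xi'):\ d(\xi,u)\leq3d(\xi,\xi'),\ d(\xi,\xi')\geq hK^{-2}\}.
$$
Then $\text{mes}\,F\geq c$ and $\text{mes}\,F'\leq C\int_{hK^{-2}}^2dt/t\leq C\log K$. On the event in (2.2), the direction of $Mu$ lies in $B$, because $|Mu|\geq1/K$. On $B$ the function $|M^{-1}\xi|$ is at least $1/K$ and varies by at most $3Kh$, so it is constant up to a factor $1.03$. By (2.3), $M^{-1}F\subset F'$, and (2.4) applies.
\end{proof}

\bigskip

\noindent
{\bf (3).} We treat the first three theorems together. Let
$$
V_x=b_x+a_x\eta_z(x),\qquad|a_x|\geq\lambda_0>0,\quad|a_x|+|b_x|\leq K_0\quad(x\in\Z),\eqno{(3.1)}
$$
where $z$ is Haar distributed and the real sequences $a,b$ are deterministic or random. We assume that for some set $\mathcal P$ of positive lower density in the primes
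$$
(z_p)_{p\in\mathcal P}\ \text{ is independent of }\ \big(a,b,(z_p)_{p\notin\mathcal P}\big).\eqno{(3.2)}
$$
In Theorems 1 and 2, $b=0$, $a$ is deterministic and $\mathcal P$ consists of all primes. Constants depend only on $\lambda_0,K_0,\mathcal P$, and $n_*$ denotes a sufficiently large one. Energies are taken in $\Sigma=[-K_0-3,K_0+3]$. Intervals are intervals of integers, and $|I|$ is the number of sites of $I$.

For $I=(x,y]$, put
$$
T(v)=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix},\qquad M_I=T(V_y)\cdots T(V_{x+1}),\qquad g(I)=\log|M_I|.
$$
If $\psi$ solves $\Delta\psi+V\psi=E\psi$ and $\Psi_x=(\psi_{x+1},\psi_x)$, then $\Psi_y=M_I\Psi_x$. We have $0\leq g(I)\leq C(|I|+1)$, and adding or removing an endpoint changes $g(I)$ by at most $C$.

We first extract independent variables from the sieve; they play the role of the free sites of \cite{BK}. Fix an interval $\Lambda$ of length $n\geq n_*$, called a \emph{window}. Say that $p$ \emph{hits} $x$ if $x+z_p\equiv0\pmod{p^2}$. Call $p$ \emph{movable} if $p\in\mathcal P$ and $p>\sqrt n$. Such a prime hits at most one site of $\Lambda$.

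A \emph{cell} is a triple $\{s,s+1,s+2\}\subset\Lambda$ such that $2$ hits $s$. It is \emph{free} if no non-movable prime hits $s+1$ or $s+2$. It is \emph{active} if it is free and exactly one movable prime hits it.

Condition on $a,b$ and the residues of the non-movable primes. For each movable $p$, condition on the cell it hits, or on $z_p$ if it hits none. This determines the active cells. Condition also on the positions of the hits in the other cells, and call the resulting $\sigma$-algebra $\mathcal F$. Given $\mathcal F$, the positions of the hits in the active cells are independent and uniform, and they determine $V$ on $\Lambda$.

A hit at $s$ has no effect, while a hit at $s+1$ or $s+2$ switches $\eta_z$ from 1 to 0 there. Since
$$
T(v-\alpha)=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}T(v)=T(v)\begin{pmatrix}1&0\\-\alpha&1\end{pmatrix},
$$
the sites $s+1,s+2$ of an active cell contribute the factor
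$$
T(b_{s+2}+a_{s+2})\ \sigma\ T(b_{s+1}+a_{s+1}),\eqno{(3.3)}
$$
with $\sigma$ distributed as in Lemma 1.

\begin{lemma}
With probability at least $1-e^{-n^{0.015}}$, every interval $J\subset\Lambda$ with $|J|\geq n^{0.52}$ contains at least $|J|n^{-0.502}$ active cells.
\end{lemma}

\begin{proof}
The interval $J$ contains at least $|J|/4-2$ cells. An odd prime $p$ hits the second or third site in at most $2(|J|/(4p^2)+1)$ of them. Since $\sum_{p\geq3}p^{-2}<\frac14$, at least $|J|/8-2\sqrt n-2$ cells survive the primes $p\leq\sqrt n$.

The number of non-movable primes $p>\sqrt n$ that hit $\Lambda$ is a sum of independent Bernoulli variables, with mean at most $2\sqrt n$. It exceeds $20\sqrt n$ with probability at most $e^{-\sqrt n}$. Outside this event, every $J$ contains at least $|J|/10$ free cells.

Fix the non-movable residues. By the density assumption and Chebyshev's estimate, the sum of $p^{-2}$ over the movable primes is at least $c/(\sqrt n\log n)$. By Chernoff's bound, at least $c|J|/(\sqrt n\log n)$ movable primes hit free cells of $J$, except with probability $\exp(-cn^{0.02}/\log n)$.

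Finally let $t=\lceil n^{0.016}\rceil$. The probability that there are $t$ disjoint pairs of movable primes, each pair hitting a common cell, is at most
$$
\frac1{t!}\Big(\sum_{\sqrt n<p<q}\frac{9n}{p^2q^2}\Big)^t\leq\frac{18^t}{t!}.
$$
If there are no such $t$ pairs, fewer than $3t$ movable primes share a cell with another one. So $J$ contains at least $c|J|/(\sqrt n\log n)-3t$ active cells. Summing the exceptional probabilities over $J$ proves the lemma.
\end{proof}

Let $e_1=(1,0)$. Call an interval $I$ with $n^{0.52}\leq|I|\leq n$ \emph{$(E,n)$-singular} if at least one of the following holds:
$$
g(I)\leq|I|n^{-0.51},\eqno{(3.4)}
$$
$$
g(I)\leq g(I_-)+g(I_+)-3g(J)-8\quad\text{for some splitting }I=I_-\cup J\cup I_+,\eqno{(3.5)}
$$
$$
\log|M_Ie_1|\leq g(I_+)-3g(J)-8\quad\text{for some splitting }I=J\cup I_+.\eqno{(3.6)}
$$
Here the pieces are consecutive intervals, listed from left to right, and $|J|\geq n^{0.52}$. An interval is \emph{$(E,n)$-clean} if it has no $(E,n)$-singular subinterval.

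A window $\Lambda$ of length $n$ is \emph{good} if for every $E\in\Sigma$ there is $x_E\in\R$ such that all $(E,n)$-singular subintervals of $\Lambda$ lie at distance at most 1 from $x_E$. This is a form of the two-box condition of \cite{DK}. It depends only on $V|_\Lambda$.

\begin{lemma}
Let $\Lambda$ be a window of length $n\geq n_*$.

{\rm(i)} For each $E\in\Sigma$, $\Lambda$ is $(E,n)$-clean with probability at least $1-e^{-n^{0.01}}$.

{\rm(ii)} $\Lambda$ is good with probability at least $1-e^{-n^{0.01}}$.
\end{lemma}

\begin{proof}
Condition on $\mathcal F$, and assume the conclusion of Lemma 2, which is $\mathcal F$-measurable. For $I\subset\Lambda$, let $B_I$ be the set of $E\in\Sigma$ for which $I$ is singular. We claim that for each fixed $E$
$$
\P[E\in B_I\mid\mathcal F]\leq e^{-n^{0.017}}.\eqno{(3.7)}
$$

For (3.4), use (3.3) and (2.1) with $\log K=|I|n^{-0.51}$ and $r\geq|I|n^{-0.502}$.

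For (3.5), fix the splitting and condition on the cells not contained in $J$. This fixes $A=M_{I_-}$ and $B=M_{I_+}$. The singular value decomposition gives unit vectors $u,v$, depending only on $A,B$, with
$$
|BM_JA|\geq\tfrac12|A|\,|B|\,|\langle M_Ju,v\rangle|.
$$
Apply (2.2) with $r\geq n^{0.018}$, for each of the $O(n)$ powers of two $K$ which can satisfy $K/2<|M_J|\leq K$. Except with probability $Cn^{3/2}e^{-cr}$, we get $|\langle M_Ju,v\rangle|>|M_J|^{-3}/800$, and then (3.5) fails. The same argument with $u=e_1$ treats (3.6). Summing over the splittings gives (3.7), and (i) follows.

Exponentiating and squaring turns each of (3.4)--(3.6) into a non-strict polynomial inequality in $E$ of degree $O(n)$. So $B_I$ is a union of $O(n^3)$ closed intervals. If $\text{dist}(I,I')\geq2$, then $B_I$ and $B_{I'}$ are independent given $\mathcal F$. If they intersect, an endpoint of a component of one of them lies in the other. By (3.7),
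$$
\P[B_I\cap B_{I'}\neq\emptyset\mid\mathcal F]\leq Cn^3e^{-n^{0.017}}.
$$
Sum over the pairs $I,I'$. Outside the resulting event, for every $E$ any two singular intervals are at distance at most 1. Helly's theorem on the line then gives $x_E$.
\end{proof}

\bigskip

\noindent
{\bf (4).} This part is deterministic. The concatenation of blocks is in the spirit of the avalanche principle \cite{GS}. As in \cite{B} and \cite{Kr}, we only control the proportion of bad intervals.

Let $n_0\geq n_*$. Call an interval $\Gamma$ of length $N\geq n_0^{400}$ \emph{$n_0$-typical} if, for every $n\in[n_0,N]$, at most $N/n$ of the windows of length $n$ meeting $\Gamma$ fail to be good. In that case, for $E\in\Sigma$, $n_0\leq n\leq N$ and $m\leq n/2$,
$$
\#\{y\in\Gamma:\ [y,y+m)\text{ is not $(E,n)$-clean}\}\leq CNm/n.\eqno{(4.1)}
$$
Indeed, each such interval lies in at least $n/2$ windows meeting $\Gamma$. Each of the at most $2N$ good windows contains at most $m+2$ of them, and the other windows account for at most $N$ incidences.

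Suppose that $I=I_1\cup J_1\cup I_2\cup\dots\cup J_{s-1}\cup I_s$ is $(E,n)$-clean, with $|I|\leq n$ and $|J_i|\geq n^{0.52}$. Applying the negation of (3.5) repeatedly gives
$$
g(I)\geq\sum_{i\leq s}g(I_i)-3\sum_{i<s}g(J_i)-8s.\eqno{(4.2)}
$$

Define scales by $\ell_0=n_0$, $\ell_1=\lceil n_0^{1.05}\rceil$ and
$$
\ell_{k+2}=s_k\ell_{k+1}+(s_k-1)\ell_k,\qquad s_k=\lceil\ell_{k+1}^{0.05}\rceil.
$$
Then $\ell_k^{1.05}\leq\ell_{k+1}\leq4\ell_k^{1.05}$. The mean growth rate on $\Gamma$ at scale $\ell_k$ is
$$
\theta_k=\frac1{N\ell_k}\sum_{y\in\Gamma}g\big([y,y+\ell_k)\big)\leq C.
$$

\begin{lemma}
If $\Gamma$ is $n_0$-typical, then $\theta_k\geq n_0^{-3}$ for all $E\in\Sigma$ and all $k$ with $\ell_k\leq N^{0.57}$.
\end{lemma}

\begin{proof}
We only consider scales up to $N^{0.57}$. Take $m=\ell_k$ and $n=\lceil\ell_k^{1.1}\rceil$ in (4.1). At least half of the intervals are clean, so that (3.4) fails for them. Hence
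$$
\theta_k\geq\tfrac12n^{-0.51}\geq\ell_k^{-0.6}.\eqno{(4.3)}
$$

Next take $j=\ell_k$, $\ell=\ell_{k+1}$, $m=\ell_{k+2}$, $s=s_k$ and $n=\lfloor\ell_k^{1.9}\rfloor$. Then $n^{0.52}\leq j$ and $2m\leq n\leq N$. Split $[y,y+m)$ into $s$ blocks of length $\ell$, separated by blocks of length $j$. If this interval is $(E,n)$-clean, (4.2) holds. If not, (4.2) holds with an additional term $-Cm$ on the right.

Average over $y\in\Gamma$ and use (4.1). Translating $\Gamma$ by at most $m$ changes $\theta_k$ and $\theta_{k+1}$ by $O(m/N)$. We obtain
$$
m\theta_{k+2}\geq s\ell\theta_{k+1}-3sj\theta_k-8s-Cm^2/n.
$$
Since $s\ell\leq m\leq s(\ell+j)$ and $j/\ell\leq\ell_k^{-0.05}$, it follows that
$$
\theta_{k+2}\geq(1-\ell_k^{-0.05})\theta_{k+1}-3\ell_k^{-0.05}\theta_k-C\ell_k^{-0.79}.
$$
By (4.3), $\theta_{k+1}\geq\frac13\ell_k^{-0.63}$. So the last term may be absorbed:
$$
\theta_{k+2}\geq(1-2\ell_k^{-0.05})\theta_{k+1}-3\ell_k^{-0.05}\theta_k.\eqno{(4.4)}
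$$

We claim that for some $k<30$
$$
\theta_k\leq\ell_k^{0.045}\theta_{k+1}.\eqno{(4.5)}
$$
Note that $n_0^4\leq\ell_{30}\leq Cn_0^{4.33}$. If (4.5) failed for every $k<30$, we would have
$$
\theta_{30}\leq C\prod_{k<30}\ell_k^{-0.045}\leq C(\ell_0/\ell_{30})^{0.9}\leq C\ell_{30}^{-0.675},
$$
which contradicts (4.3).

If (4.5) holds for $k$, then (4.4) gives $\theta_{k+2}\geq(1-5\ell_k^{-0.005})\theta_{k+1}$. In particular (4.5) holds for $k+1$, and so at all later scales. The product of the factors $1-5\ell_k^{-0.005}$ is at least $\frac12$, because $n_0\geq n_*$. Together with (4.3), this gives $\theta_k\geq\frac12\ell_{30}^{-0.6}\geq n_0^{-3}$ for all $k$.
\end{proof}

We pass from averages to individual solutions. Put $\beta=\frac14n_0^{-3}$. Call a site $x$ \emph{regular} for $E$ if every real solution satisfies
$$
|\Psi_x|\leq e^{-\beta N}\max(|\Psi_{x-N}|,|\Psi_{x+N}|).\eqno{(4.6)}
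$$

\begin{lemma}
Let $E\in\Sigma$ and $N\geq n_0^{400}$.

{\rm(i)} If $(x-N,x]$ and $(x,x+N]$ are $n_0$-typical and their union is $(E,40N)$-clean, then $x$ is regular.

{\rm(ii)} If $(0,N]$ is $n_0$-typical and $(E,40N)$-clean, then every solution with $\psi_0=0$ satisfies $|\Psi_0|\leq e^{-\beta N}|\Psi_N|$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be one of these intervals of length $N$. Put $j=\lceil(40N)^{0.52}\rceil$, and choose a scale $\ell=\ell_k\in[N^{0.54},N^{0.57}]$. Let $y$ run through the points of $\Gamma$ in one residue class modulo $\ell+j$. Use (4.2) with $g(J_i)\leq Cj$, and discard $O(\ell)$ sites at the ends of $\Gamma$. This gives
$$
g(\Gamma)\geq\sum_yg\big([y,y+\ell)\big)-CjN/\ell-C\ell.
$$
Averaging over the residue classes and applying Lemma 4, we get
$$
g(\Gamma)\geq\tfrac12Nn_0^{-3}-CN^{0.98}\geq\tfrac13Nn_0^{-3}.\eqno{(4.7)}
$$
For (ii), let $J$ consist of the first $j$ sites of $\Gamma$. As (3.6) fails, $\log|M_\Gamma e_1|\geq g(\Gamma)-Cj\geq\beta N$.

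For (i), put $A=M_{(x-N,x]}$ and $B=M_{(x,x+N]}$. Let $J=(x,x+j]$. As (3.5) fails, $|BA|\geq e^{-Cj}|A|\,|B|$. For a unit vector $u$, write
$$
BA=Bu\,(A^Tu)^T+Bu^\perp(A^Tu^\perp)^T,
$$
and note that $|A^Tu^\perp|=|A^{-1}u|$. It follows that
$$
\frac{|Bu|}{|B|}+\frac{|A^{-1}u|}{|A|}\geq\frac{|BA|}{|A|\,|B|}\geq e^{-Cj}.
$$
By (4.7), $\max(|Bu|,|A^{-1}u|)\geq e^{\beta N}$, which is (4.6).
\end{proof}

\bigskip

\noindent
{\bf (5).} We now prove localization, still assuming only (3.1) and (3.2). We use Schnol's theorem (see \cite{DF}).

\begin{proposition}
For a bounded potential on $\Z$ or $\Z_+$, the spectral measures are carried by the energies which admit a real solution $\psi\neq0$ with $|\psi_n|\leq C(1+|n|)$, and with $\psi_0=0$ in the half-line case.
\end{proposition}

Let $N\geq n_0^{400}$ and $\Lambda=(x_0-20N,x_0+20N]$. Let $\mathcal A(x_0,N,n_0)$ be the event that $\Lambda$ is good and that, for every $n\in[n_0,N]$, at most $N/n$ of the windows of length $n$ meeting $\Lambda$ fail to be good. By Lemma 3 and Markov's inequality, its complement has probability at most
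$$
e^{-(40N)^{0.01}}+\sum_{n\geq n_0}41ne^{-n^{0.01}}\leq e^{-n_0^{0.009}}.\eqno{(5.1)}
$$
On this event all subintervals of $\Lambda$ of length $N$ are $n_0$-typical. By Lemma 5, for every $E\in\Sigma$,
$$
x\text{ is regular whenever }|x-x_0|\leq19N\text{ and }|x-x_E|>N+1.\eqno{(5.2)}
$$
If $x_0=0$ and $|x_E|>N+1$, the conclusion of Lemma 5(ii) also holds.

Suppose that $\mathcal A(0,N,n_0)$ occurs for all large $N=2^k$, with some $n_0=n_0(N)$. Let $\psi$ be as in Proposition 1. If $|x_E|>N+1$, then $|\Psi_0|\leq C_\psi Ne^{-\beta N}$, on the line as well as on the half-line. Since $\Psi_0\neq0$ and $\beta N\geq N^{0.9}$, this is impossible for large $N$. So $|x_E|\leq N+1$, and (5.2) gives
$$
|\psi_x|\leq C_\psi Ne^{-\beta N}\qquad\text{for }3N\leq|x|\leq6N.\eqno{(5.3)}
$$
These ranges cover all large $|x|$. Hence $\psi\in\ell^2$, and the spectrum is pure point.

\noindent
{\it Proof of Theorem 2.} Take $n_0(2^k)=\lceil(\log k)^{120}\rceil$. Then (5.1) is summable in $k$. By the Borel--Cantelli lemma, the preceding paragraph applies almost surely, and (5.3) gives (1.2).

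For (1.3), we may assume $|x-y|$ large. Take $N=\lfloor|x-y|/4\rfloor$ and $n_0=\lfloor N^{1/400}\rfloor$. On $\mathcal A(x,N,n_0)$, for every $E$ at least one of $x,y$ is regular. Let $\psi$ run through a real orthonormal basis of eigenfunctions. By (4.6), Cauchy--Schwarz and Parseval,
$$
\sup_t|\langle\delta_y,e^{-itH_z}\delta_x\rangle|\leq\sum_\psi|\psi_x\psi_y|\leq Ce^{-\beta N}.
$$
Off this event the left side is at most 1, and (5.1) completes the estimate. On $\Z_+$ with $x=1$, take $x_0=0$ and use Lemma 5(ii) in place of the regularity of $x$. \qed

\noindent
{\it The stationary case, and proof of Theorem 1.} Suppose that $V$ is stationary. By the maximal ergodic theorem and Lemma 3,
$$
\P\Big[\sup_{R\geq1}\frac{\#\{|x|\leq R:\ (x,x+n]\text{ is not good}\}}{2R+1}>\frac1{43n}\Big]\leq Cne^{-n^{0.01}}.
$$
This is summable in $n$. So almost surely there is a finite $n_0=n_0(V)$ for which the counting condition in $\mathcal A(0,N,n_0)$ holds for all $N$. The window $(-20N,20N]$ is good for all large $N=2^k$, again by Borel--Cantelli. Hence (5.3) holds with $\beta$ independent of $N$. This is Anderson localization, with decay rate at least $\beta/7$.

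Almost every $V$ is generic for its ergodic component. In Lemma 4, take $\Gamma=(0,N]$, and let $N\to\infty$ and then $k\to\infty$. This shows that the Lyapunov exponent of the component is at least $n_0^{-3}$ at every $E\in\Sigma$. Outside $\Sigma$ we have $|E-V_x|\geq3$, and the exponent is at least $\log2$.

If $V$ is ergodic, Birkhoff's theorem gives the counting condition for the finitely many $n\in[n_*,n_0(V))$, once $N$ is large. We may then take $n_0=n_*$, so the rates are not random. This applies to $V=\lambda\eta_z$, because the rotation $z\mapsto z+1$ of $\G$ is ergodic. \qed

\bigskip

\noindent
{\bf (6).} We prove Theorem 3. Identify $j\in\Z$ with its image in $\G$. After passing to a subsequence, the measures
$$
\frac1{N_k}\sum_{j<N_k}\delta_{(S^j\mathcal L,\,j)}
$$
converge to a measure $\rho$ on $\{1,-1\}^\Z\times\G$. It is invariant under $(\ve,z)\mapsto(S\ve,z+1)$, and its marginals are $\kappa$ and Haar measure.

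The law of $\ve\eta_z$ under $\rho$ is $\nu$. To see this, restrict (1.1) to the primes $p\leq Y$. This makes each coordinate of $\ve\eta_z$ continuous. It changes that coordinate on a set of $\rho$-measure $O(1/Y)$, and for a set of $j$ of upper density $O(1/Y)$. Now let $Y\to\infty$.

Let $\mathcal P$ be the set of primes in the hypothesis. Let $\chi$ be a character of $\G$ which is non-trivial on the factor $\Z/p^2\Z$ for some $p\in\mathcal P$. Then $\chi(1)$ is a root of unity of order divisible by $p$. The bounded function $f=\E_\rho[\chi(z)\mid\ve]$ satisfies $f\circ S=\chi(1)f$. If $f\neq0$, a power of $f$ would be an eigenfunction with eigenvalue $e^{2\pi i/p}$. Therefore $f=0$.

Since this holds for all such $\chi$, we have (3.2) with $a=\lambda\ve$ and $b=0$. The stationary case of (5) now gives Theorem 3. \qed

\bigskip

\noindent
{\bf (7).} For Theorem 4 we compare $\mu^2$ with $\eta_z$, using a uniform version of Mirsky's theorem \cite{M}.

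\begin{lemma}
Let $\ell$ be large, $X\geq e^{100\ell^2}$, and let $x$ be uniform in $[1,X]$. The laws of $(\mu^2(x+h))_{1\leq h\leq\ell}$ and $(\eta_z(h))_{1\leq h\leq\ell}$ differ by at most $e^{-\ell}$ in total variation.
\end{lemma}

\begin{proof}
Fix $\mathcal H\subset[1,\ell]$. Let $A_p$ be the event that $p^2$ divides $x+h$, resp.\ $z_p+h$, for some $h\in\mathcal H$. Put $Y=e^{5\ell}$. In both models, the union of the $A_p$ with $p>Y$ has probability $O(\ell/Y+\ell X^{-1/2})$.

An intersection of $k$ events $A_p$ is a union of at most $\ell^k$ residue classes. So its probabilities in the two models differ by at most $\ell^k/X$. Apply Bonferroni's inequalities to the $A_p$ with $p\leq Y$, truncating at $k=10\ell$. Since $\sum p^{-2}<\frac12$, the truncation error in the Haar model is at most $(\ell/2)^k/k!\leq e^{-10\ell}$. The discrepancies between the two models add up to $O((Y\ell)^k/X)=O(e^{-\ell^2})$.

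Hence the two probabilities that no $A_p$ occurs differ by at most $e^{-4\ell}$. By inclusion--exclusion over $\mathcal H$, the total variation distance is at most $4^\ell e^{-4\ell}$.
\end{proof}

From now on $V=\lambda\mu^2$, $X$ is large, $N=\lfloor\frac1{20}\sqrt{\log X}\rfloor$ and $\ell=2N$. Expectations and probabilities refer to the potential $\lambda\eta_z$. Let $H_I$ be the restriction of $H$ to $I$. Recall that for $|I|\geq2$ the entries of $M_I$ are $\pm\det(H_{I'}-E)$, where $I'$ is $I$ with none, one or both of its endpoints removed.

Part (i) rests on the following standard facts; see \cite{R} for the first and \cite{DF} for the second.

\begin{proposition}
Let $V$ be bounded.

{\rm(a)} If $X^{-1}\log|M_{(0,X]}|\to\gamma>0$, there is a solution with $X^{-1}\log|\Psi_X|\to-\gamma$, and the limit is $\gamma$ for every solution independent of it.

{\rm(b)} The integral over $w\in\R$ of the spectral measure of $\delta_1$ for $H+w\langle\delta_1,\cdot\rangle\delta_1$ is Lebesgue measure.
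\end{proposition}

\noindent
{\it Proof of Theorem 4(i).} We remove resonances by averaging in the energy, as \cite{B} does, but with a summable error. Norms $\|\cdot\|_4$ are taken in $E$ over an arbitrary fixed compact interval, on which the constants may depend.

Let $A,B$ be symmetric matrices of the same size with spectra in $\Sigma$. Let $\xi$ be the difference of their eigenvalue counting functions. Then $|\xi|\leq\text{rank}(A-B)$, and
$$
\log\Big|\frac{\det(A-E)}{\det(B-E)}\Big|=\text{p.v.}\int_\Sigma\frac{\xi(E')}{E-E'}\,dE'.
$$
By the theorem of M.~Riesz, this function has $L^4$ norm at most $C\,\text{rank}(A-B)$. Cutting a bond is a perturbation of rank two. Cutting off the endpoints of $I$, we find
$$
\big\|g(I)-\log|\det(H_I-E)|\,\big\|_4\leq C.
$$
Cutting $(0,X]$ into $s$ intervals $I_i$ then gives $\|g((0,X])-\sum g(I_i)\|_4\leq Cs$. Make the cuts along a residue class modulo $\ell$, average over the class, and apply Lemma 6. The result is
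$$
\Big\|\frac1Xg\big((0,X]\big)-\frac1\ell\,\E g\big((0,\ell]\big)\Big\|_4\leq\frac C\ell\leq\frac C{\sqrt{\log X}}.
$$
The fourth powers are summable along $X_i=\lfloor\exp(i^{2/3})\rfloor$, and $X_{i+1}/X_i\to1$. Therefore $X^{-1}g((0,X])\to\gamma(E)$ for almost every $E\in\R$. By Theorem 1 the limit is at least $c$.

By Proposition 2(b), for almost every $w$ the remaining energies have zero spectral measure. At all other energies, Proposition 2(a) shows that the solution in Proposition 1 decays at the rate $\gamma(E)$. \qed

\noindent
{\it Proof of Theorem 4(ii).} Fix $E\in\Sigma$ and take $n_0=\lfloor N^{1/400}\rfloor$, so that $\beta N\geq1$. By (5.1) and Lemmas 3(i) and 5(i), a given site is regular for $\lambda\eta_z$ with probability at least $1-e^{-N^c}$. Regularity depends on only $\ell$ values of the potential. By Lemma 6, at most $2e^{-N^c}X$ sites of $(N,X+N]$ fail to be regular for $\lambda\mu^2$.

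Hence there is a run of $R=\lfloor\frac14e^{N^c}\rfloor$ consecutive regular sites. Start in its middle and apply (4.6) $\lfloor R/(3N)\rfloor$ times. This gives an interval $I$ in the run with $|M_I|\geq e^{R/(4N)}$. So, for a smaller $c>0$ independent of $E$, there is $[u,v]\subset[2,2X]$ with
$$
|\det(H_{[u,v]}-E)|\geq Q:=\exp\big(e^{(\log X)^c}\big).\eqno{(7.1)}
$$

We conclude as in \cite{DT}. Let $\zeta$ lie on the boundary of the rectangle
$$
\text{Re}\,\zeta\in\Sigma,\qquad|\text{Im}\,\zeta|\leq(1+|t|)^{-1},
$$
and choose $[u,v]$ for $E=\text{Re}\,\zeta$. Write $G=(H-\zeta)^{-1}$ and $G_I=(H_I-\zeta)^{-1}$. All these operators have norm at most $1+|t|$. For $n>v$, two applications of the resolvent identity give
$$
G(1,n)=G(1,u-1)\,G_{[u,v]}(u,v)\,G_{[u,\infty)}(v+1,n).
$$
The eigenvalues of $H_{[u,v]}$ are real, so by Cramer's rule and (7.1)
$$
|G_{[u,v]}(u,v)|=|\det(H_{[u,v]}-\zeta)|^{-1}\leq1/Q.
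$$
Thus $\|1_{n>2X}G\delta_1\|\leq(1+|t|)^2/Q$ on the contour. There we also have $|e^{-it\zeta}|\leq e$. Cauchy's formula for $e^{-itH}$ gives (1.4), after adjusting the constants. \qed

\bigskip

\noindent
{\bf (8).} Parts (3)--(5) were written for an arbitrary background, and we record what they prove in that generality.

\begin{theorem}
Let $V$ satisfy (3.1) and (3.2). Then $\Delta+V$, on $\Z$ and on $\Z_+$, almost surely has pure point spectrum with eigenfunctions satisfying (1.2), and (1.3) holds as in Theorem 2. If $V$ is also stationary, the eigenfunctions almost surely decay exponentially, and the Lyapunov exponent of almost every ergodic component has a positive lower bound on $\R$.
\end{theorem}

For example, take any bounded ergodic potential, even one with purely absolutely continuous spectrum. Adding $\lambda\eta_z$ to it, with $z$ independent and $\lambda\neq0$ arbitrarily small, produces Anderson localization throughout the spectrum.

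\end{document}
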